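\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\sq}{\square}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vel}{\mathsf{v}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Periodic Ising models with couplings of arbitrary sign]{Asymptotics of spin
correlations in periodic planar Ising models with couplings of arbitrary sign}
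\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the phase diagram and the long-distance asymptotics of the spin
correlations for every doubly periodic planar Ising model in zero field at positive
temperature. The couplings may have arbitrary signs, so frustrated models are included.
One inequality between four partition functions of a single cell decides whether the
model is disordered, critical or ordered. Every critical point belongs to Onsager's
universality class: up to local constants and a linear change of coordinates, the
critical and near-critical multi-point correlations are asymptotic to those of the
square lattice ferromagnet. This gives the exponents $1/4$ and $1/8$ and the
Painlev\'e~III scaling function. The proofs rest on a minimum principle that survives
frustration and on a localization theorem for Pfaffians.
\end{abstract}

\maketitle

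\section{Introduction}

Much of what is known exactly about spin correlations in the two-dimensional Ising model
comes from Toeplitz determinants. The row and diagonal correlations of the square
lattice are such determinants, and their asymptotics give the spontaneous magnetization
and the critical decay; see \cite{MW,DIK}. Basor, Ehrhardt, Gharakhloo, Its and Li
\cite{BEGIL} proved a strong Szeg\H{o} theorem for bordered Toeplitz determinants and
deduced that the long-range order next to the diagonal equals that on the diagonal.
Behind this result stands a general question. Which features of the asymptotics survive
a change of the direction, of the lattice and of the couplings?

We answer this question for all doubly periodic planar models, at all positive
temperatures. The main point is that the couplings need not be ferromagnetic.

Let $\cG$ be a connected, locally finite, simple graph, drawn in the plane with
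polygonal edges and without crossings. Assume that it is invariant under a lattice
$\Lambda$ of rank two, with finite quotient. Let $K=(K_e)$ be any real
$\Lambda$-periodic function on the edges. We consider spins $\sigma_v=\pm1$ with the
formal weight $\exp\sum_{uv}K_{uv}\sigma_u\sigma_v$, so that the temperature is absorbed
in $K$. A Gibbs state is called \emph{periodic} if it is invariant under a subgroup of
finite index in $\Lambda$. For a finite set $X$ of vertices put
$\sigma_X=\prod_{v\in X}\sigma_v$, and call $X$ even or odd according to its cardinality.

There are four characters $\ep:\Lambda\to\{\pm1\}$. They give the partition functions of
one cell with periodic and antiperiodic boundary conditions,
\begin{equation}\label{Zeps}
Z_\ep=\sum_{\sigma:\ \sigma_{v+\la}=\ep(\la)\sigma_v}\
\exp\sum_{uv\in E(\cG)/\Lambda}K_{uv}\sigma_u\sigma_v .
\end{equation}
Define
\begin{equation}\label{Delta}
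\Delta(K)=\frac{2\max_\ep Z_\ep}{\sum_\ep Z_\ep}-1 .
\end{equation}
If $\Delta(K)\ge0$, the maximum is attained at only one character, which we call
\emph{dominant}.

\begin{theorem}\label{thm1}
For every $\cG$ and $K$, all periodic Gibbs states give the same value
$\langle\sigma_X\rangle$ to each even set $X$, and this value is continuous in $K$. Let
$X,Y$ be odd sets, let $\la\in\Lambda$ tend to infinity in an arbitrary manner, and let
$\ep$ be the dominant character when $\Delta(K)\geq0$.
\begin{enumerate}
\item[(i)] If $\Delta(K)<0$, there is exactly one periodic Gibbs state, and for some
$c>0$
\[
\langle\sigma_X\sigma_{Y+\la}\rangle=O(e^{-c|\la|}).
\]
\item[(ii)] If $\Delta(K)=0$, there is exactly one periodic Gibbs state. There are
$L\in GL_2(\R)$ and real numbers $a_X$, not all zero, such that
\[
\langle\sigma_X\sigma_{Y+\la}\rangle=\ep(\la)\,\big(a_Xa_Y+o(1)\big)\,|L\la|^{-1/4}.
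\]
\item[(iii)] If $\Delta(K)>0$, the periodic Gibbs states are the mixtures of two distinct
states $\mu^\pm$, which are exchanged by the spin flip. With $M_X=\mu^+(\sigma_X)$,
\[
\langle\sigma_X\sigma_{Y+\la}\rangle=\ep(\la)\,M_XM_Y+O(e^{-c|\la|}).
\]
\end{enumerate}
\end{theorem}

Thus the long-range order is the same in all directions, and its period is at most twice
that of the couplings. Part (ii) is a special case of our second theorem. We mark the
objects that belong to the isotropic ferromagnet on $\Z^2$ by the sign $\sq$. Its
coupling is denoted by $\kappa$, and $\sinh2\kappa_c=1$.

\begin{theorem}\label{thm2}
Let $\Delta(K_c)=0$, with dominant character $\ep$. Then $\nabla\Delta(K_c)\ne0$. There
are real numbers $b_X$, indexed by the odd sets and not all zero, and analytic functions
$L_K\in GL_2(\R)$ and $\kappa(K)$ defined near $K_c$, with
\[
\kappa(K)-\kappa_c=(\alpha+o(1))\,\Delta(K),\qquad \alpha>0,
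\]
that have the following property. Fix an even $n$, odd sets $X_1,\dots,X_n$ and $C_0>1$.
Let $K\to K_c$ and $R\to\infty$, and let $\la_i\in\Lambda$ and $z_i\in\Z^2$ satisfy
\begin{equation}\label{regime}
\begin{gathered}
|z_i-L_K\la_i|\le C_0,\qquad \min_{i\ne j}|z_i-z_j|\ge R,\qquad R\,|\Delta(K)|\le C_0,\\
\text{and either}\quad\max_{i,j}|z_i-z_j|\le C_0R\quad\text{or}\quad R\,\Delta(K)\ge1/C_0.
\end{gathered}
\end{equation}
Then
\begin{equation}\label{main}
\Big\langle\prod_{i=1}^n\sigma_{X_i+\la_i}\Big\rangle_K
=\Big(\prod_{i=1}^n\ep(\la_i)\,b_{X_i}+o(1)\Big)\,
\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle^\sq_{\kappa(K)} .
\end{equation}
\end{theorem}

To make this explicit, we recall three facts about the square lattice. For
$\kappa>\kappa_c$ the spontaneous magnetization is $(1-\sinh^{-4}2\kappa)^{1/8}$
\cite{MW}. There are a constant $\mathcal C>0$ and a positive continuous function $F$
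with $F(0)=1$ such that
\begin{equation}\label{sq2}
\langle\sigma_0\sigma_z\rangle^\sq_\kappa\sim\mathcal C^2F(t)\,|z|^{-1/4},
\qquad |z|\to\infty,\quad(\kappa-\kappa_c)|z|\to t\in\R .
\end{equation}
The function $F$ is expressed through a Painlev\'e~III transcendent; see \cite{WMTB} and
\cite[Theorem 1.1]{CIM}. Finally, if $z_i/R$ tend to distinct points $w_i$, then
$R^{n/8}\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle^\sq_{\kappa_c}$ tends to
$\mathcal C^nW(w_1,\dots,w_n)$ \cite[Section 1.1]{CHI}, where
\[
W(w_1,\dots,w_n)=\Big(2^{-n/2}\sum_{\nu\in\{\pm1\}^n,\ \sum\nu_i=0}\ \prod_{i<j}
|w_i-w_j|^{\nu_i\nu_j/2}\Big)^{1/2}.
\]

\begin{corollary}\label{cor}
Let $\Delta(K_c)=0$, and put $L=L_{K_c}$ and $a_X=\mathcal Cb_X$.
\begin{enumerate}
\item[(a)] If $n$ is even and $\la_i/R$ tend to distinct points $w_i$, then
\[
R^{n/8}\Big\langle\prod_i\ep(\la_i)\sigma_{X_i+\la_i}\Big\rangle_{K_c}\to
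a_{X_1}\cdots a_{X_n}\,W(Lw_1,\dots,Lw_n).
\]
\item[(b)] If $K\to K_c$, $\la\to\infty$ and $\Delta(K)|L\la|\to t\in\R$, then
\[
\ep(\la)\,|L\la|^{1/4}\langle\sigma_X\sigma_{Y+\la}\rangle_K\to a_Xa_Y\,F(\alpha t).
\]
\item[(c)] If $K\to K_c$ with $\Delta(K)>0$, and the two states $\mu^\pm$ are suitably
labelled, then
\[
M_X(K)=(b_X+o(1))\,\big(8\sqrt2\,\alpha\,\Delta(K)\big)^{1/8}.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
Along a ray $K=\beta K^0$ the differences $2Z_\ep-\sum_{\ep'}Z_{\ep'}$ are exponential
polynomials in $\beta$ that do not vanish at $\beta=0$. Hence there are finitely many
critical temperatures. There may be none, or several \cite{VLO}. The magnetization
exponent is $1/8$ whenever the ray crosses the critical hypersurface transversally.
\end{remark}

\begin{remark}
On the triangular lattice with couplings $K_1,K_2,K_3$, put $\xi_j=e^{-2K_j}$. The four
numbers $Z_\ep$ are proportional to $1$, $\xi_1\xi_2$, $\xi_2\xi_3$, $\xi_3\xi_1$. One
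recovers the critical condition $\xi_1\xi_2+\xi_2\xi_3+\xi_3\xi_1=1$ of \cite{Ho}, and
the absence of a transition in the isotropic antiferromagnet \cite{Wa}. The latter model
has correlation exponent $1/2$ at zero temperature \cite{St}. So the assumption that the
couplings are finite cannot be dropped.
\end{remark}

\begin{remark}
Individual amplitudes may vanish, for example that of a spin whose couplings are all
zero. This is why the theorems concern odd sets. If all $K_e>0$, Griffiths' inequality
shows that every single spin has a nonzero amplitude. For general signs we do not prove
that some single spin does. We also do not treat non-periodic Gibbs states or domains
with a boundary.
\end{remark}

For ferromagnets, a large part of this picture is known. The critical condition was found
by Li \cite{Li} and by Cimasoni and Duminil-Copin \cite{CD}, using Harnack curves.
Chelkak, Izyurov and Mahfouf \cite{CIM} proved the critical and massive universality of
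spin correlations on isoradial graphs. Building on Chelkak's s-embeddings \cite{Ch},
Mahfouf \cite{Ma1} proved the universality of critical spin correlations for all doubly
periodic ferromagnets; see also \cite{Ma2} for critical exponents. These works use
positive couplings in an essential way, through Harnack curves, s-embeddings or
correlation inequalities.

Frustrated models have been studied one lattice at a time since \cite{Wa,Ho}; see
\cite{Di} for a survey. Recently de Tili\`ere and Rey \cite{TR} studied those on
isoradial graphs whose spectral curve has genus one. Kenyon, Sun and Wilson \cite{KSW}
computed finite-size corrections for non-bipartite dimer models under the hypothesis that
the zeros of the characteristic polynomial on the torus are nondegenerate nodes. Read and
Ludwig \cite{RL} gave a physical argument that positive Boltzmann weights exclude a
metallic phase in random-bond models. To our knowledge, neither the phase diagram nor the
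critical behavior was known for general signs.

The proof has two parts. First, Smirnov's primitive of the square of a fermion
\cite{Sm,CS} obeys a two-sided maximum principle in a ferromagnet \cite{Ch}. We observe
that one side remains true for all real couplings. Together with a convexity argument,
this shows that the symbol of the Kasteleyn matrix has at most one singular point, and
that this point is a nondegenerate node (Theorem~\ref{zeros}).

Second, a spin correlation is the Pfaffian of this matrix with the signs reversed along a
cut. Such twisted operators are also central in \cite{Du2}. We construct a congruence,
with a decaying kernel, between the matrices of the given model and of the square
lattice. It fails to commute with the twisting only near the ends of the cut. The ratio
of the two correlations is therefore asymptotically a product of local constants. This is
a two-dimensional relative of Basor's localization theorem for Toeplitz determinants
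\cite{Ba}. Correlation inequalities are used only on the square lattice.

\subsection{Outline}
In Section~\ref{sec2} we locate the zeros of the symbol and express the correlations of
all periodic Gibbs states as Pfaffians. In Section~\ref{sec3} we develop the localization
method and prove Theorems~\ref{thm1} and~\ref{thm2} and Corollary~\ref{cor}.
Section~\ref{sec4} contains two appendices on the square lattice. The letter $c$ denotes
positive constants that may change from line to line.

\section{Ising correlations as Pfaffians and the zeros of the symbol}\label{sec2}

\subsection{The Kasteleyn matrix}
Put $\xi_e=e^{-2K_e}\in(0,\infty)$. The domain walls of a spin configuration are the
edges whose two spins differ. The weight of the configuration is proportional to
$\xi(D)=\prod_{e\in D}\xi_e$, where $D$ is its set of domain walls.

We use the version $\cF$ of the Fisher graph that appears in \cite{Du1}. In each face of
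$\cG$, of degree $d$, draw a polygon $c_1\dots c_d$ counterclockwise, with one vertex
near each corner of the face. These vertices are called \emph{corners}. Outside the
polygon place \emph{terminals} $t_1,\dots,t_d$, and join $t_j$ to $c_j$ and $c_{j+1}$.
This subgraph is a \emph{city}, and its edges have weight $1$. The two terminals that
face each other across an edge $e$ of $\cG$ are joined by a \emph{long edge} of weight
$\xi_e$.

Suppose some terminals of a city are removed. A perfect matching of the rest can use
$c_jc_{j+1}$ only if $t_j$ was removed, so the usable edges form one cycle. There are
thus two matchings if the number of removed terminals is even, and none otherwise.
Consequently the long edges of a perfect matching of $\cF$ are the domain walls of a spin
configuration, and each set of domain walls has two completions in each city.

Let $A$ be a periodic Kasteleyn matrix of $\cF$. It is real and antisymmetric, $|A(x,y)|$
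is the weight of the edge $xy$, and
\begin{equation}\label{Kast}
\prod A(x,y)<0\quad\text{along the counterclockwise boundary of each face of }\cF .
\end{equation}
By Kasteleyn's lemma \cite{Ka}, two matchings that differ along one cycle in the plane
have the same sign in the Pfaffian if and only if the cycle encloses an even number of
vertices. Let $J$ be the matrix $A$ at $\xi=0$. It is block diagonal, with one invertible
block for each city.

Choose a cell of $\cF$ that consists of whole cities. The symbol of a periodic matrix $B$
is
\[
\wh B(k)_{xy}=\sum_{\la\in\Lambda}B(x,y+\la)e^{ik\cdot\la},\qquad k\in\R^2/\Lambda^*,
\]
where $x,y$ lie in the cell and $\Lambda^*=\{k:k\cdot\Lambda\subset2\pi\Z\}$. The matrix
$B$ is real if and only if
\begin{equation}\label{real}
\wh B(-k)=\overline{\wh B(k)},
\end{equation}
and then $B^T$ has the symbol $\wh B^*$. In particular $i\wh A(k)$ is Hermitian. Define
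$k_\ep$ by $e^{ik_\ep\cdot\la}=\ep(\la)$.

On the torus, the sign of a matching in the Pfaffian is given by a quadratic form of its
homology class modulo $2$, and all four forms arise from Kasteleyn orientations \cite{CR}.
We choose the orientation for which the trivial class has the sign opposite to the other
three. Let $\wt Z_\ep=\frac12e^{-\sum K_e}Z_\ep$. This is the sum of $\xi(D)$ over the
domain walls on $\cG/\Lambda$ that occur in \eqref{Zeps}. Then, as polynomials in $\xi$,
\begin{equation}\label{torus}
\Pf\wh A(k_\ep)=\pm2^{\#\text{faces of }\cG/\Lambda}\,
\Big(2\wt Z_\ep-\sum_{\ep'}\wt Z_{\ep'}\Big).
\end{equation}

A \emph{gauge transformation} replaces $\sigma_v$ by $\tau_v\sigma_v$ and $K_{uv}$ by
$\tau_u\tau_vK_{uv}$, where $\tau_v=\pm1$ and $\tau_{v+\la}=\ep(\la)\tau_v$ for some
character $\ep$. It permutes the $Z_\ep$, and the statements of our theorems are
unaffected by it. We may use it to make the dominant character trivial. Let $\Theta(\xi)$
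be the expression in parentheses in \eqref{torus} for the trivial character. Call $K$
\emph{normalized} if $\xi$ can be joined to $0$ by a path of positive weights on which
$\Theta>0$.

\begin{lemma}\label{gauge}
If $\Delta(K)>0$, some gauge transform of $K$ is normalized. If $\Delta(K)=0$, some gauge
transform of $K$ is a limit of normalized points.
\end{lemma}

\begin{proof}
Let $\Theta$ be any polynomial that is affine in each variable, and suppose it is
positive at a point with positive coordinates. We claim that this point can be joined,
within $\{\Theta>0\}$, to a point where one positive monomial exceeds the sum of the
moduli of all the others. Write $\Theta=\Theta_0+\xi_e\Theta_1$. At least one $\Theta_i$
is positive at the given point, and by induction there is a suitable path for $\Theta_i$.
First move $\xi_e$ towards $0$ if $i=0$, or towards $\infty$ if $i=1$. This keeps $\Theta$
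positive. If we move it far enough, we can then follow the path for $\Theta_i$. This
proves the claim.

In our case, after the dominant character is made trivial, the positive monomial belongs
to a periodic configuration $\tau$. The gauge transformation by $\tau$ turns it into the
constant monomial. We then multiply $\xi$ by a factor that decreases to $0$.

For the second statement, note that $\Theta$ is a nonconstant harmonic function. So it
takes positive values near each of its zeros. Since there are finitely many gauge
transformations, the first statement finishes the proof.
\end{proof}

\subsection{A minimum principle}
Consider a solution of $Af=0$. By \eqref{Kast}, after changes of sign at the vertices we
may assume that in each city
\[
A(c_j,c_{j+1})=A(c_j,t_j)=A(t_j,c_{j+1})=1,
\]
where functions are continued antiperiodically in $j$. The equation at $c_j$ says that
$f(c_j)+f(t_j)+f(c_{j+1})$ does not depend on $j$. Being antiperiodic, this sum is zero.

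Let $e=uv$ be an edge of $\cG$, directed from $u$ to $v$. Let $t=t_j$ be the terminal on
its left and $\bar t$ the terminal on its right, and write $A(t,\bar t)=\varsigma\xi_e$
with $\varsigma=\pm1$. Put $a=f(c_j)$ and $b=f(c_{j+1})$, and let $a',b'$ be the
corresponding values for $\bar t$. Thus $a$ and $b'$ sit at $u$, while $b$ and $a'$ sit
at $v$. The equation $Af=0$ is equivalent to the following relations for all edges:
\begin{equation}\label{prop}
\begin{aligned}
f(t)&=-(a+b), & b-a&=\varsigma\xi_e(a'+b'),\\
f(\bar t)&=-(a'+b'),\qquad & b'-a'&=-\varsigma\xi_e(a+b).
\end{aligned}
\end{equation}
This equivalence remains true if the signs of some long edges are changed. From
\eqref{prop} we get
\begin{equation}\label{bprime}
2b'=-\varsigma\big(\xi_e^{-1}(a-b)+\xi_e(a+b)\big).
\end{equation}

If $f$ is a real solution, then $A(x,y)f(x)f(y)$ is a divergence-free flow on $\cF$. It
has a stream function $H_f$ on the faces of $\cF$: the flow along an edge is the value of
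$H_f$ on its right minus the value on its left. Each vertex of $\cG$ lies in its own face
of $\cF$, and by \eqref{prop}
\begin{equation}\label{H}
H_f(v)-H_f(u)=-A(t,\bar t)f(t)f(\bar t)=a^2-b^2 .
\end{equation}

\begin{lemma}\label{minimum}
Let $f$ be a real solution of $Af=0$. If the restriction of $H_f$ to the vertices of
$\cG$ attains its minimum, then $f=0$.
\end{lemma}

\begin{proof}
Let the minimum be attained at $u$. By \eqref{H}, $|b|\le|a|$ for every edge directed out
of $u$. Suppose that $a\ne0$ for one such edge. Then $a-b$ and $a+b$ have the sign of $a$
or vanish, and they do not both vanish. By \eqref{bprime}, $b'$ is nonzero and has the
sign of $-\varsigma a$. If $c$ and $c'$ are the corners that carry $a$ and $b'$, this says
\[
f(c')\,A(c',\bar t)A(\bar t,t)A(t,c)\,f(c)>0 .
\]
This inequality does not depend on the changes of sign made above. Since $f(c')\ne0$, we
can repeat the argument for the next edge at $u$, and so for all of them. The paths
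$c'\bar t\,t\,c$ make up the counterclockwise boundary of the face of $\cF$ that contains
$u$. The product of the inequalities contradicts \eqref{Kast}.

Hence $a=b=0$ for all edges out of $u$, and the minimum is also attained at every
neighbor of $u$. Since $\cG$ is connected, $f$ vanishes on all corners, and by
\eqref{prop} on all terminals.
\end{proof}

\subsection{The zeros of the symbol}

\begin{theorem}\label{zeros}
If $\Delta(K)\ne0$, then $\wh A(k)$ is invertible for every $k$. If $\Delta(K)=0$ and
$\ep$ is dominant, then $\wh A(k)$ is singular only at $k_\ep$, and its kernel there has
dimension two. In a real basis of this kernel, the compression of
$k\cdot\nabla\wh A(k_\ep)$ is $iS_1(k)$, where $S_1(k)$ is real symmetric and
$\det S_1(k)<0$ for all $k\in\R^2\setminus\{0\}$. Moreover $\nabla\Delta(K)\neq0$.
\end{theorem}

\begin{proof}
Identify $\psi\in\ker\wh A(k)$ with a solution of $A\psi=0$ that satisfies
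$\psi(x+\la)=e^{ik\cdot\la}\psi(x)$. Its \emph{velocity} is
\[
\vel(\psi)=\langle\psi,i\nabla\wh A(k)\psi\rangle
=-\sum_{x,y,\la}\la\,A(x,y+\la)\re\big(\overline{\psi(x)}\psi(y+\la)\big)\in\R^2 .
\]
Up to the factor $-2$, this is the homology class, on the torus $\R^2/\Lambda$, of the
periodic divergence-free flow $j_\psi(x,y)=A(x,y)\re(\overline{\psi(x)}\psi(y))$. Call
$\psi$ \emph{admissible} if it is nonzero and, in the case $2k=0$, real.

\emph{Step 1. Let $\psi_1,\dots,\psi_r$ be admissible, and let their momenta $k_l$ be
distinct up to sign. Then $\sum_l\vel(\psi_l)\ne0$.}

Suppose the sum is zero. Put
\[
f_\zeta=\sum_{2k_l=0}\zeta_l\psi_l+\sqrt2\sum_{2k_l\ne0}\re(\zeta_l\psi_l),
\]
where $\zeta_l=\pm1$ in the first sum and $|\zeta_l|=1$ in the second. Expand the flow of
$f_\zeta$. One part is $\sum_lj_{\psi_l}$. It is homologous to zero, so it has a periodic
stream function. Every other term is a monomial in $\zeta,\bar\zeta$ times a
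divergence-free flow on which $\Lambda$ acts by a nontrivial character. Such a flow has a
unique stream function on which $\Lambda$ acts by the same character, because the
constant of integration can be adjusted.

We thus obtain stream functions $H_\zeta$ of $f_\zeta$ that are continuous in $\zeta$ and
satisfy $H_\zeta(v+\la)=H_{\zeta'}(v)$, where $\zeta'_l=\zeta_le^{ik_l\cdot\la}$. By
compactness, $H_\zeta(v)$ attains its minimum over all $\zeta$ and $v$.
Lemma~\ref{minimum} gives $f_\zeta=0$ for some $\zeta$. This is impossible, because
solutions with different momenta are linearly independent.

\emph{Step 2. The sets of velocities.} Let $\mathcal W_k$ be the set of velocities of unit
vectors in $\ker\wh A(k)$. It is convex by the Toeplitz--Hausdorff theorem, and
$\mathcal W_{-k}=\mathcal W_k$.

If $2k=0$, then $\wh A(k)$ is real and antisymmetric, and its kernel has even dimension.
Also $\vel(f+ig)=\vel(f)+\vel(g)$ for real $f,g$. So $\mathcal W_k$ is the convex hull of
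the set $\mathcal E_k$ of velocities of real unit vectors. By Step~1,
$0\notin\mathcal E_k$. If the dimension exceeds two, then $\mathcal E_k=\mathcal W_k$:
indeed, the image of the unit sphere of $\R^d$, $d\ge3$, under two quadratic forms is
convex \cite{Br}. If the dimension is two, then $\mathcal E_k$ is an ellipse, possibly
degenerate.

\emph{Step 3. Suppose that one of these ellipses surrounds $0$.} Then the real vectors of
this kernel take every nonzero velocity. By Step~1 there is no other singular point. The
quadratic form of $S_1(k)$ is $-k\cdot\vel$, which takes both signs if $k\neq0$. Hence
$\det S_1(k)<0$.

\emph{Step 4. Suppose that none of them surrounds $0$.} Then each point of each
$\mathcal W_k$ is the velocity of an admissible vector of momentum $k$. By Step~1 and the
convexity of the $\mathcal W_k$, the convex hull of the compact set $\bigcup_k\mathcal W_k$
does not contain $0$. So there is $k^*\in\Lambda^*$ with $k^*\cdot\vel>0$ on this set.

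Assume that $\wh A(k_0)$ is singular, and follow the closed curve $k_0+\beta k^*$,
$0\le\beta\le1$. At every singular point on it, the derivative of $i\wh A$ is positive
definite on the kernel. The number of positive eigenvalues of $i\wh A$ therefore increases
at each singular point, and it is constant between them. This is impossible on a closed
curve. So in this case there are no singular points.

Steps 3 and 4, together with \eqref{torus}, prove all assertions but the last.

\emph{Step 5. The gradient.} Let $\Delta(K)=0$, and let $f,g$ be a real basis of the
kernel. The derivative of $\Pf\wh A(k_\ep)$ in $\xi_e$ is a nonzero multiple of
$f(t)g(\bar t)-f(\bar t)g(t)$. Suppose it vanishes for all $e$. By \eqref{prop}, the
vectors $(f(c),g(c))$ at the four corners around any edge then lie on one line through the
origin.

Fix a line. Keep these vectors where they lie on it, and replace them by zero elsewhere.
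The result still satisfies the corner relations in \eqref{prop}, so it gives an element
of the kernel. At least two lines occur, since $f$ and $g$ are independent. Hence the
kernel has a basis $f_1,f_2$ whose members are never both nonzero around the same edge.
Only long edges contribute to $\vel$, so
$\vel(\beta_1f_1+\beta_2f_2)=\beta_1^2\vel(f_1)+\beta_2^2\vel(f_2)$. The ellipse is then
degenerate, a contradiction.
\end{proof}

For $m\in\R$ and $k\in\R^2$ put
\[
d_m(k)=\begin{pmatrix}ik_1&m+ik_2\\-m+ik_2&-ik_1\end{pmatrix},
\qquad\text{so that}\qquad d_m(k)^2=-(m^2+|k|^2)I .
\]

\begin{lemma}\label{normal}
Let $\Delta(K_c)=0$, with trivial dominant character. For $(k,K)$ near $(0,K_c)$,
\begin{equation}\label{nf}
\wh A(k)=U(k)\big[(d_m(\ell k)+\rho(k))\oplus\mathsf D(k)\big]U(k)^* .
\end{equation}
All terms are analytic in $(k,K)$ and satisfy \eqref{real}. The matrices $U$ and
$\mathsf D$ are invertible, $\ell=\ell_K\in GL_2(\R)$, $\rho(k)=O(|k|^3)$, and $m=m(K)$ is
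$\Delta(K)$ times a positive analytic function.
\end{lemma}

\begin{proof}
Split off the kernel at $(0,K_c)$ by a constant orthogonal matrix, and take the Schur
complement. This gives a factorization like \eqref{nf} with a $2\times2$ block
\[
\mathsf a(k)=\mu(k)\begin{pmatrix}0&1\\-1&0\end{pmatrix}+iS(k),
\]
where $\mu$ is real and even, and $S$ is real symmetric and odd. Let $S_1$ be the linear
part of $S$. At $K_c$ it is the matrix of Theorem~\ref{zeros}, and $\mu(0)=0$.

Replace $\mathsf a$ by $(I+i\mathsf r)\mathsf a(I+i\mathsf r)^*$, where $\mathsf r(k)$ is
real and linear in $k$. Then $\mu$ becomes
$(1+\det\mathsf r)\mu-(\mathsf rS-S\mathsf r^T)_{12}$. The entries of $S_1$ span the linear
forms, so $\mathsf r\mapsto(\mathsf rS_1-S_1\mathsf r^T)_{12}$ maps onto the quadratic
forms. By the implicit function theorem we can choose $\mathsf r$, analytic in $K$, so
that the quadratic part of $\mu$ disappears. At $K_c$ this does not change $S_1$.

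The plane $S_1(\R^2)$ contains no nonzero semidefinite matrix. It is therefore orthogonal,
for the trace form, to a unique positive definite matrix $\mathsf p$ of trace one.
Multiplying $\mathsf a$ on both sides by $\mathsf p^{1/2}$ makes $S_1$ traceless. Now
$\mathsf a=d_m(\ell k)+O(|k|^3)$ with $\ell$ invertible. Taking Pfaffians at $k=0$ and
using \eqref{torus}, we see that $m$ is $\Delta$ times a nonvanishing analytic function.
Its sign is fixed by conjugating with $\operatorname{diag}(1,-1)$ if necessary.
\end{proof}

\subsection{Periodic Gibbs states}
Let $G$ be an antisymmetric matrix. Let $\mathbb E_G$ be the linear functional on
polynomials in anticommuting variables $\theta_x$ that vanishes in odd degree and satisfies
$\mathbb E_G[\theta_{x_1}\cdots\theta_{x_{2j}}]=\Pf(-G(x_a,x_b))_{a,b}$. For antisymmetric
$E$ put
\begin{equation}\label{Pi}
\Pi(E,G)=\mathbb E_G\exp\Big(\frac12\sum_{x,y}E(x,y)\theta_x\theta_y\Big)
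=\sum_{I}\Pf(E_I)\Pf(-G_I),
\end{equation}
where $I$ runs over the finite even sets of indices. For finite matrices,
$\Pi(E,B^{-1})=\Pf(B+E)/\Pf B$.

Write $\|E\|_1=\sum|E(x,y)|$. If $|G(x,y)|\le g$ for all $x,y$, then by Hadamard's
inequality the terms with $|I|=2j$ contribute at most $(2j)^{j/2}(g\|E\|_1)^j/j!$. Hence
\begin{equation}\label{Lip}
\text{$\Pi(\cdot,G)$ is entire, and Lipschitz on $\|\cdot\|_1$-balls, uniformly for bounded $g$.}
\end{equation}
We have $\Pi(E,G)^2=\det(I+GE)$ if $E$ has finite support. The same holds if
$\|E\|_1<\infty$ and $G$ is bounded on $\ell^2$.

For a set $\gamma$ of edges of $\cG$, let $\partial\gamma$ be the set of its vertices of odd
degree. Let $A_\gamma$ be $A$ with $\xi_e$ replaced by $-\xi_e$ for $e\in\gamma$. For finite
$\gamma$, let $P_\gamma$ be the exponential in \eqref{Pi} with $E=A_\gamma-A$.

\begin{proposition}\label{gibbs}
All periodic Gibbs states have the same even correlations, and these are continuous in $K$.
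If $\Delta(K)\ne0$ and $\gamma$ is finite, then
\begin{equation}\label{corr}
\langle\sigma_{\partial\gamma}\rangle=\Pi(A_\gamma-A,A^{-1}).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Delta\ne0$. Consider the model on the torus $\cG/h\Lambda$, summed over the four
boundary conditions. We have $\sigma_{\partial\gamma}=(-1)^{|D\cap\gamma|}$. By
\eqref{torus} for this torus, the expectation of $\sigma_{\partial\gamma}$ is a combination
of four quantities $\Pi(A_\gamma-A,G_{h,\ep})$, where the $G_{h,\ep}$ are the inverses of the
four Kasteleyn matrices. The coefficients are the numbers $\frac12-Z_\ep/\sum Z_{\ep'}$ of
the large torus. They are bounded, and their sum is $1$. The entries of $G_{h,\ep}$ are
Riemann sums that converge to those of $A^{-1}$, by Theorem~\ref{zeros}. As $h\to\infty$ we
obtain a flip-symmetric, $\Lambda$-invariant Gibbs state $\mu_0$ that satisfies
\eqref{corr}.

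Near a point with $\Delta=0$, make the dominant character trivial. Then
$\|\wh A(k)^{-1}\|\le c/|k|$ uniformly, by Lemma~\ref{normal}. So the matrix $G$ with symbol
$\wh A^{-1}$ is defined and entrywise continuous in $K$. A limit of Gibbs states is a Gibbs
state. Thus $\mu_0$ exists for all $K$, is continuous in $K$, and satisfies
$\mu_0(\sigma_{\partial\gamma})=\mathbb E_GP_\gamma$, where $G$ has an integrable symbol.

Let $\mu$ be another periodic Gibbs state. Put
$\Phi=\sigma_{\partial\gamma}-\mu_0(\sigma_{\partial\gamma})$, and let $\Phi_\la$ be its
translates. We show that $\mu(\Phi)=0$, using a Gram bound as in constructive fermionic
field theory \cite{GK}. Let $I_0$ be the set of variables in $P_\gamma$. For $x,y\in I_0$,
\[
G(x+\la,y+\la')=\int g_{xy}(k)e^{ik\cdot(\la-\la')}\,dk,
\]
with an integrable matrix function $g$ and normalized measure $dk$. Take $h$ large and such
that $\mu$ is invariant under $h\Lambda$. For $\la,\la'\in h\Lambda$ we may replace $g$ by its
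average $g_h$ over the shifts by $h^{-1}\Lambda^*$. On $I_0+h\Lambda$ write $G=G^d+G^o$, where
$G^d$ consists of the blocks with $\la=\la'$. Then $G^o$ is given by the same integral with
the function $g_h-\int g$. The $L^1$ norm $\delta_h$ of this function tends to zero, as one
sees by approximating $g$ by continuous functions. The polar decomposition writes the
entries of $G^o$ as inner products of vectors of norm at most $\delta_h^{1/2}$. By Gram's
inequality, $|\Pf G^o_I|\le\delta_h^{|I|/2}$.

By Wick's rule, $\mathbb E_G$ may be computed by making the contractions with $G^d$ first.
This replaces each translate of $P_\gamma-\mu_0(\sigma_{\partial\gamma})$ by a translate of a
fixed even polynomial with no constant term. Therefore
$|\mu_0(\prod_{\la\in\mathcal S}\Phi_\la)|\le(c\delta_h)^{|\mathcal S|}$ for every finite
$\mathcal S\subset h\Lambda$. For $|\beta|<1/2$ it follows that
\[
\mu_0\Big(\prod_{\la\in\mathcal S}(1+\beta\Phi_\la)\Big)\le(1+c\delta_h)^{|\mathcal S|}.
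\]
Let $\mathcal S$ be the part of $h\Lambda$ in a square of side $r$. The marginals of two Gibbs
states on such a square differ by a factor of at most $e^{cr}$. Jensen's inequality now gives
\[
|\mathcal S|\,\mu(\log(1+\beta\Phi))\le cr+c\delta_h|\mathcal S| .
\]
Let $r\to\infty$ and then $h\to\infty$. We get $\mu(\log(1+\beta\Phi))\le0$ for both signs of
$\beta$, so $\mu(\Phi)=0$. Every even set is of the form $\partial\gamma$.
\end{proof}

The next lemma shows that every local even polynomial in $\theta$ is a spin observable.

\begin{lemma}\label{insert}
Let $\Sigma$ be a simple cycle of $\cG$, and let $P$ be an even polynomial in the variables
of the cities inside $\Sigma$. One can assign to $P$ an even function $\Phi_P$ of the spins
on $\Sigma$, continuous in $K$ and covariant under $\Lambda$, with the following property. If
$\Delta\neq0$, if $\Sigma_1,\Sigma_2$ bound disjoint closed discs, and if the finite set
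$\gamma$ has no edge strictly inside them, then
\[
\mathbb E_{A^{-1}}[P_1P_2P_\gamma]=\langle\Phi_{P_1}\Phi_{P_2}\sigma_{\partial\gamma}\rangle .
\]
\end{lemma}

\begin{proof}
Write each of the four Pfaffians on a large torus as a Berezin integral. Expand it according
to the set $D_0$ of long edges across $\Sigma$ that are used. Let $\mathcal I(D_0,P)$ be the
resulting integral over the variables inside $\Sigma$, with $P$ inserted. It vanishes if
$|D_0|$ is odd.

If $|D_0|$ is even, then $\mathcal I(D_0,1)$ is a signed sum over the matchings of the inner
graph with the terminals of $D_0$ removed. Such matchings exist, because the inner faces are
connected through inner edges. They all have the same sign, because no cycle of the inner
graph encloses a removed terminal. So $\mathcal I(D_0,1)\ne0$. Inserting $P$ therefore
multiplies the contribution of each matching by
$\Phi_P=\mathcal I(D_0,P)/\mathcal I(D_0,1)$, which is a function of the domain walls on
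$\Sigma$. Do this for both cycles, and pass to the limit as in Proposition~\ref{gibbs}.
\end{proof}

\section{Asymptotics of twisted Pfaffians: operator theory approach}\label{sec3}

\subsection{General results}
We consider matrices whose indices have positions in the plane, with a bounded number of
indices in each unit disc. For the Fisher graph, we mark a point in each face of $\cG$,
periodically, and give this position to all vertices of the city. Let $\omega(r)$ be either
$(1+r)^{1/2}$ or $e^{cr}$. The matrices with finite norm
\[
\|B\|=\sum_{d\in\Z^2}(1+|d|)\,\omega(|d|)\sup_{|y-x-d|\le1}|B(x,y)|
\]
form an algebra $\mathfrak A$ of bounded operators on $\ell^2$, and
$\|BC\|\le c\|B\|\|C\|$. For the first weight, $\mathfrak A$ contains the matrices with
entries $O((1+|x-y|)^{-4})$.

Call a point \emph{generic} if it lies on no line through two distinct positions or vertices
of the graphs in question, and on no horizontal line through one of them. A \emph{cut}
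$\Gamma$ is either a finite union of polygonal arcs that avoid the positions and join
generic points $p_1,\dots,p_n$ in pairs, or the horizontal ray to the left of one generic
point $p_1$. Let $\epsilon_\Gamma(x,y)=\pm1$ be the parity of the intersection of the segment
$[x,y]$ with $\Gamma$. Define
\[
B^\Gamma(x,y)=\epsilon_\Gamma(x,y)B(x,y),\qquad
\|E\|_\loc=\sum_{x,y}|E(x,y)|\,\min_i\omega\big(\max(|x-p_i|,|y-p_i|)\big).
\]
Note that $J^\Gamma=J$. We call $E$ \emph{localized} if $\|E\|_\loc<\infty$.

\begin{lemma}\label{local}
With $c$ depending only on $n$, $\omega$ and the density of the indices,
\[
\|B^\Gamma C^\Gamma-(BC)^\Gamma\|_\loc\le c\|B\|\|C\|,\qquad
\|BE\|_\loc+\|EB\|_\loc\le c\|B\|\|E\|_\loc .
\]
Moreover $\|e^{Q^\Gamma}-(e^Q)^\Gamma\|_\loc$ is bounded in terms of $c$ and $\|Q\|$. If
$\Gamma$ is bounded, then $\|B^\Gamma-B\|_1<\infty$.
\end{lemma}

\begin{proof}
We have $\epsilon_\Gamma(x,w)\epsilon_\Gamma(w,y)=\epsilon_\Gamma(x,y)$ unless the triangle
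$xwy$ contains some $p_i$. Suppose it does, and let $w-x$ and $y-w$ be within distance $1$ of
$d$ and $d'$. Then $p_i-x$ is within distance $2$ of the triangle with vertices $0,d,d+d'$.
So there are at most $c(1+|d|)(1+|d'|)$ such triples. For each of them the weight in
$\|\cdot\|_\loc$ is at most $c\,\omega(|d|)\omega(|d'|)$. Summing over $d$ and $d'$ gives the
first bound. The second follows from $\omega(r+r')\le\omega(r)\omega(r')$.

By induction, $\|(Q^\Gamma)^j-(Q^j)^\Gamma\|_\loc\le j(c\|Q\|)^j$, which gives the statement
on exponentials. If $\Gamma$ is bounded, only $O(1+|d|)$ segments with $|y-x-d|\le1$ meet it.
This gives the last statement.
\end{proof}

For real antisymmetric $B,C\in\mathfrak A$ write $B\sim C$ if
\[
B=OCO^T,\qquad O=e^{Q_1}\cdots e^{Q_r},\qquad Q_j\in\mathfrak A\text{ real}.
\]
In that case put $O_\Gamma=e^{Q_1^\Gamma}\cdots e^{Q_r^\Gamma}$. The following exact formula
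is the source of all our asymptotics.

\begin{proposition}\label{exact}
Let $B\sim C$. Let $\wt B,\wt C$ be antisymmetric, with $\wt B-B^\Gamma$ and $\wt C-C^\Gamma$
localized. Then
\begin{equation}\label{E}
E=O_\Gamma^{-1}\wt B\,(O_\Gamma^{-1})^T-\wt C
\end{equation}
is antisymmetric, and $\|E\|_\loc$ is bounded in terms of the norms of the data, uniformly in
the cut. If $\Gamma$ is bounded and $C,\wt C$ are invertible on $\ell^2$, then
\begin{equation}\label{exactf}
\Pi(\wt B-B,B^{-1})=\Pi(\wt C-C,C^{-1})\;\Pi(E,\wt C^{-1}).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{local}, the map $B\mapsto B^\Gamma$ preserves products and exponentials modulo
localized matrices. This gives the first assertion.

For complex $\zeta$, let $O_\zeta$ be the product of the exponentials of
$Q_j+\zeta(Q_j^\Gamma-Q_j)$. Put $B_\zeta=B+\zeta(\wt B-B)$ and
$C_\zeta=O_\zeta^{-1}B_\zeta(O_\zeta^{-1})^T$. Each $Q_j^\Gamma-Q_j$ has summable entries and
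zero diagonal. Since $\det(e^{Q+Q'}e^{-Q})=e^{\tr Q'}$ for $Q'$ of trace class, we get
$\det(O_\zeta O^{-1})=1$. Hence $\det(B_\zeta B^{-1})=\det(C_\zeta C^{-1})$.

The entire functions $\Pi(B_\zeta-B,B^{-1})$ and $\Pi(C_\zeta-C,C^{-1})$ thus have equal
squares, and both equal $1$ at $\zeta=0$. So they coincide. At $\zeta=1$ we have
$C_1=\wt C+E$. The same argument gives
\[
\Pi(\wt C+\zeta E-C,C^{-1})=\Pi(\wt C-C,C^{-1})\,\Pi(\zeta E,\wt C^{-1}),
\]
and \eqref{exactf} follows.
\end{proof}

To produce congruences we use the following identity. If $\mathsf b,\mathsf c$ are
skew-Hermitian matrices and $\|\mathsf c\mathsf b^{-1}-I\|<1$ in the operator norm, then
\begin{equation}\label{root}
\mathsf c=e^{\mathsf q}\,\mathsf b\,e^{\mathsf q^*},\qquad
\mathsf q=\tfrac12\log(\mathsf c\mathsf b^{-1}).
\end{equation}
Indeed, $(\mathsf c\mathsf b^{-1})\mathsf b=\mathsf b(\mathsf c\mathsf b^{-1})^*$, so
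$e^{\mathsf q}\mathsf b=\mathsf be^{\mathsf q^*}$. Dividing a path into short steps, we obtain
the next lemma.

\begin{lemma}\label{path}
Let two real periodic antisymmetric matrices be joined by a continuous path of such matrices
with smooth, everywhere invertible symbols. Then they are related by $\sim$, with periodic
$Q_j$ whose entries decay faster than any power. If the symbols are real analytic, the
entries decay exponentially.
\end{lemma}

We now fix the cuts that we shall use. Let $V=\bigcup_{i=1}^n(X_i+\la_i)$, where $n$ is even
and the $X_i$ are odd. Choose generic points $p_i$ at bounded distance from $\la_i$, and let
$R'$ be the least distance between them. Choose $\Gamma$ so that, in the disc of radius
$R'/3$ about each $p_i$, it is the radius that points to the left. Add to $\Gamma$ the
segments from $p_i$ to the vertices of $X_i+\la_i$. Let $\gamma$ be the set of edges whose
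dual edges meet the resulting chain an odd number of times. Then $\partial\gamma=V$, and we
write $A_V=A_\gamma$.

Away from the $p_i$, a dual edge and the segment between its ends meet $\Gamma$ with the same
parity. So $\|A_V-A^\Gamma\|_\loc$ is bounded. The same construction with one odd set $X$ and
the ray from a generic point $q$ defines a matrix $A_X$.

\subsection{The ordered phase}\label{ordered}
We prove Theorem~\ref{thm1}(iii). By Lemma~\ref{gauge} we may assume that $K$ is normalized,
so that $\ep=1$. Theorem~\ref{zeros} and Lemma~\ref{path} give $A\sim J$, with an exponential
weight $\omega$. Take $p_i=\la_i+q$ with $q$ generic. Apply Proposition~\ref{exact} with
$B=A$, $\wt B=A_V$ and $C=\wt C=J$. By \eqref{corr},
\[
\langle\sigma_V\rangle=\Pi(E,J^{-1}).
\]

Let $E_X$ be the matrix \eqref{E} for $A_X$ and the ray from $q$, and define
$M_X=\Pi(E_X,J^{-1})$. The entries of $E$ whose two indices are not both within $R'/6$ of one
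$p_i$ have total size $O(e^{-cR'})$. The other entries differ from those of the translate of
$E_{X_i}$ only through terms of the matrix products that leave the disc of radius $R'/3$.
These terms also have total size $O(e^{-cR'})$. Since $J^{-1}$ is block diagonal,
\eqref{Lip} gives
\begin{equation}\label{cluster}
\Big\langle\prod_{i=1}^n\sigma_{X_i+\la_i}\Big\rangle=\prod_{i=1}^nM_{X_i}+O(e^{-cR'}).
\end{equation}

Next we show that the $M_X$ are not all zero. Fix $X$, and let $O_q$ be $O_\Gamma$ for the ray
from $q$. Choose a finitely supported antisymmetric matrix $N$ that is close to
$-O_qE_XO_q^T$ in $\|\cdot\|_1$. Then $E_X+O_q^{-1}N(O_q^{-1})^T$ is small, so the value of
$\Pi(\cdot,J^{-1})$ at this matrix is nonzero. Take $n=2$, $X_1=X_2=X$, $\la_1=0$ and
$\la_2=\la$. Add $N$ and its translate $N_\la$ to $\wt B$. The argument above shows that
\[
\Pi(A_V+N+N_\la-A,\,A^{-1})
\]
has a nonzero limit as $\la\to\infty$. Choose a cycle $\Sigma$ around $X$ and the support of
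$N$. Apply Lemma~\ref{insert}, putting into $P_1,P_2$ the exponentials of $N,N_\la$ and the
inner edges of $\gamma$. The last display becomes $\langle\Phi\,\Phi_\la\rangle$ for a fixed
odd local function $\Phi$. Since $\Phi$ is a linear combination of the $\sigma_Y$ with $Y$ odd,
\eqref{cluster} shows that $M_{X_0}\ne0$ for some $X_0$.

It remains to describe the states. Let $\mu_0$ be the symmetric state. By the ergodic theorem,
the averages of $\sigma_{X_0+\la}/M_{X_0}$ over large squares converge to a tail measurable,
$\Lambda$-invariant variable $\bar\sigma$. By \eqref{cluster},
$\mu_0(\bar\sigma^2)=\mu_0(\bar\sigma^4)=1$, so $\bar\sigma=\pm1$. Hence
$\mu^\pm=(1\pm\bar\sigma)\mu_0$ are periodic Gibbs states, and $\mu^\pm(\sigma_X)=\pm M_X$ for
odd $X$.

Again by \eqref{cluster}, the averages of $\sigma_{X+\la}$ over any subgroup of finite index
converge to $M_X\bar\sigma$ in $L^2(\mu_0)$. If $\mu$ is a periodic Gibbs state, the sum of
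$\mu$ and its spin flip is $2\mu_0$, so $\mu\le2\mu_0$. Thus
$\mu(\sigma_X)=M_X\,\mu(\bar\sigma)$ for all odd $X$, and $\mu$ is a mixture of $\mu^+$ and
$\mu^-$. \qed

\subsection{A congruence with the square lattice}
Let $\Delta(K_c)=0$. By Lemma~\ref{gauge} we may assume that $K_c$ is a limit of normalized
points. For the square lattice with $\kappa\geq0$ we have
$\Delta^\sq=2(1+e^{-2\kappa})^{-2}-1$. This function has a simple zero at $\kappa_c$, and all
$\kappa>\kappa_c$ are normalized. Apply Lemma~\ref{normal} to both models, and define
$\kappa(K)$ and $T_K$ by
\[
m^\sq(\kappa(K))=m(K),\qquad \ell^\sq_{\kappa(K)}T_K^T=\ell_K,\qquad L_K=T_K^{-1}.
\]
Then $\kappa(K)$ has the behavior stated in Theorem~\ref{thm2}.

Draw the square lattice in the same plane as $\cG$ by the map $z\mapsto T_Kz+s$, where
$s\in\R^2$ is arbitrary. The two lattices need not be commensurate. In terms of the momentum
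$k$ of this plane, both normal forms contain the same matrix $d_m(\ell k)$. We now use matrices
indexed by the disjoint union of $\cF$ and $\cF^\sq$, with the weight $\omega(r)=(1+r)^{1/2}$.

\begin{proposition}\label{congruence}
For $K$ near $K_c$ and $\kappa=\kappa(K)$,
\[
A\oplus J^\sq\sim J\oplus A^\sq .
\]
The number of factors is fixed, and $|Q_j(x,y)|\le c(1+|x-y|)^{-4}$ uniformly in $K$ and $s$.
Each entry of $Q_j$ is continuous in $(K,s)$. Translating $\cF$ by $-\la$ and $\cF^\sq$ by $-z$
has the same effect on $Q_j$ as replacing $s$ by $T_Kz+s-\la$.
\end{proposition}

\begin{proof}
Fix a small disc about $k=0$ that embeds in both momentum tori and on which both normal forms
hold. Choose smooth even functions $\chi,\vartheta,\eta$ supported in it, such that
\[
0\le\chi\le1,\qquad \chi=1\text{ on }\operatorname{supp}\vartheta,\qquad
\vartheta=\tfrac\pi2\text{ on }\operatorname{supp}\eta,\qquad \eta\ge0,\quad\eta(0)>0 .
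\]
Define $A_1$ by replacing $\rho$ with $(1-\chi)\rho$ in \eqref{nf}. Define $A_2$ by also
replacing $m$ with $m+\eta(k)$. Outside the disc both symbols equal $\wh A$. Define $A_1^\sq$
and $A_2^\sq$ in the same way.

\emph{Step 1. $A\sim A_1$.} Apply \eqref{root} to $\mathsf b=d_m(\ell k)+(1-\chi)\rho$ and
$\mathsf c=\mathsf b+\chi\rho$, and let $\wh Q=U(\mathsf q\oplus0)U^{-1}$. If the disc is small,
then $\|\mathsf b^{-1}\|\le c/|k|$ uniformly in $K$. Since $\rho$ is analytic and $O(|k|^3)$,
the derivatives of $\wh Q$ of order $j$ are $O(|k|^{2-j})$. Use a dyadic partition of unity.
The annulus $|k|\asymp2^{-l}$ contributes $O\big(2^{-4l}(1+2^{-l}|x-y|)^{-5}\big)$ to $Q(x,y)$.
The sum over $l$ is $O((1+|x-y|)^{-4})$. Continuity in $K$ follows by dominated convergence.

\emph{Step 2. $A_2\sim J$.} For $K$ near $K_c$ we have $m+\eta(0)>0$. So the smooth symbol of
$A_2$ is everywhere invertible, and \eqref{root} relates $A_2(K)$ to $A_2(K_c)$ by one factor
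that is continuous in $K$. Fix a normalized $K_0$ near $K_c$. We deform $A_2(K_c)$ to
$A_2(K_0)$, then scale $\eta$ to zero, then scale $\chi$ to zero. Finally we follow a path from
$K_0$ to $\xi=0$ on which $\Theta>0$. The symbols stay smooth and invertible, because $m(K_0)>0$
and by Theorem~\ref{zeros}. Lemma~\ref{path} applies.

Steps 1 and 2 hold for the square lattice as well.

\emph{Step 3. $A_1\oplus A_2^\sq\sim A_2\oplus A_1^\sq$.} Use the Fourier transforms of the two
lattices, with phases $e^{-ik\cdot\la}$ and $e^{-ik\cdot(T_Kz+s)}$, normalized to be unitary for
Lebesgue measure in $k$. A smooth matrix function on the disc, with compact support, then
defines an operator on the direct sum of the two $\ell^2$ spaces. Its entries are Schwartz
functions of the displacement between the two cells. They are real if \eqref{real} holds.

Let $\mathsf s$ act as
$\left(\begin{smallmatrix}0&I_2\\-I_2&0\end{smallmatrix}\right)$ on the two $2\times2$ blocks of
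the normal forms, and as zero on the blocks of $\mathsf D$ and $\mathsf D^\sq$. Put
\[
\wh Q=\vartheta\,(U\oplus U^\sq)\,\mathsf s\,(U\oplus U^\sq)^{-1}.
\]
On the support of $\vartheta$, the two blocks of $A_1\oplus A_2^\sq$ are $d_m(\ell k)$ and
$d_{m+\eta}(\ell k)$. Where $\eta\ne0$, the rotation $e^{\vartheta\mathsf s}$ exchanges them.
Where $\eta=0$ they are equal, and the rotation preserves their direct sum. Hence
$e^Q(A_1\oplus A_2^\sq)e^{Q^T}=A_2\oplus A_1^\sq$.

Together, the three steps give
$A\oplus J^\sq\sim A_1\oplus A_2^\sq\sim A_2\oplus A_1^\sq\sim J\oplus A^\sq$. The remaining
assertions are clear from the construction.
\end{proof}

\subsection{The disordered phase}\label{disordered}
We prove Theorem~\ref{thm1}(i). The relevant invariant is the parity of the number of zero modes
at the end of a cut, as in Kitaev's analysis of vortices \cite{Ki}. Recall that the dimension of
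the kernel modulo $2$ is locally constant on the space of real antisymmetric Fredholm operators
\cite{AS}. Call it the index. It is unchanged by compact antisymmetric perturbations and by
congruences.

If $\Delta\ne0$, then $A^{-1}\in\mathfrak A$. By Lemma~\ref{local}, $(A^{-1})^\Gamma$ inverts
$A_X$ modulo compact operators. So the index of $A_X$ is defined, and it is constant on each
component of $\{\Delta<0\}$. We claim that it is odd.

First consider the square lattice with $X=\{0\}$. At $\kappa=0$ the corner relations in
\eqref{prop} reduce to $b'=-\varsigma a$ for every directed edge. They link only corners at the
same vertex. By \eqref{Kast}, the product of the signs $-\varsigma$ around a vertex is $-1$,
except at the vertex $0$, where the cut changes it to $+1$. So the kernel has dimension one, and
the index is odd for all $0\le\kappa<\kappa_c$.

In general, a component of $\{\Delta<0\}$ is not the whole space, so it has a boundary point
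$K_c$. After a gauge transformation, Proposition~\ref{congruence} applies to the points of the
component near $K_c$, and there $\kappa(K)<\kappa_c$. The first part of
Proposition~\ref{exact}, for a ray, gives
\[
A_X\oplus J^\sq=O_\Gamma\big(J\oplus A^\sq_{\{0\}}+E\big)O_\Gamma^T
\]
with $E$ compact. This proves the claim. In particular, $A_X$ is never invertible on this
component.

The symbol of $A^TA$ is positive and real analytic. So $A^TA=e^Q$, where the entries of $Q$ decay
exponentially. Let $V=X\cup(Y+\la)$. By \eqref{corr}, and since $\det(e^{Q^\Gamma}e^{-Q})=1$,
\[
\langle\sigma_V\rangle^4=\det\big(A_V^TA_Ve^{-Q}\big)=\det\big(A_V^TA_Ve^{-Q^\Gamma}\big).
\]
By Lemma~\ref{local}, the last operator is $I$ plus a matrix whose localized norm is bounded for
an exponential weight. Truncating as in the proof of \eqref{cluster}, we get
\[
\langle\sigma_V\rangle^4=\det\big(A_X^TA_Xe^{-Q^{\Gamma_0}}\big)
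\det\big(A_Y^TA_Ye^{-Q^{\Gamma_0}}\big)+O(e^{-c|\la|}),
\]
where $\Gamma_0$ is the ray. Both determinants vanish, which proves the exponential decay.

Finally, let $\mu$ be a periodic Gibbs state and let $X$ be odd. Since
$\langle\sigma_X\sigma_{X+\la}\rangle\to0$, the averages of $\sigma_{X+\la}$ over the periods of
$\mu$ tend to $0$ in $L^2(\mu)$. So $\mu(\sigma_X)=0$, and $\mu=\mu_0$. \qed

\subsection{Proof of Theorem \ref{thm2}}
The gradient was treated in Theorem~\ref{zeros}. We keep the setting of
Proposition~\ref{congruence}, so that $\ep=1$. It suffices to prove \eqref{main} along a
subsequence of any given sequence of data, with constants $b_X$ that do not depend on the sequence.
By the continuity in Proposition~\ref{gibbs}, we may perturb $K$ slightly, enlarge $C_0$, and
assume that $\Delta(K)\ne0$ along the sequence.

\emph{Step 1. The exact formula.} The vectors $T_Kz_i+s-\la_i$ are bounded, so we may assume that
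they converge to limits $s_i$. Choose $q_i$ generic for the pair of graphs $\cG$ and
$T_{K_c}\Z^2+s_i$. Choose generic points $p_i=\la_i+q_i+o(1)$. Using the same cut $\Gamma$ for both
graphs, form $A_V$ and $A^\sq_{V'}$, where $V'=\{z_1,\dots,z_n\}$. The matrix $A^\sq_{V'}$ is
invertible by \eqref{corr}, because $\langle\sigma_{V'}\rangle^\sq>0$. Proposition~\ref{exact},
with $\wt B=A_V\oplus J^\sq$ and $\wt C=J\oplus A^\sq_{V'}$, gives
\begin{equation}\label{ratio}
\frac{\langle\sigma_V\rangle_K}{\langle\sigma_{V'}\rangle^\sq_{\kappa(K)}}=\Pi(E,G),
\qquad G=\big(J\oplus A^\sq_{V'}\big)^{-1}.
\end{equation}
The norm $\|E\|_\loc$ is bounded. By Lemma~\ref{bound} below, the entries of $G$ are uniformly
bounded.

\emph{Step 2. The limit of $E$.} Label the indices near $p_i$ by translating $\cF$ by $-\la_i$ and
$\cF^\sq$ by $-z_i$. Since $q_i$ is generic, each sign $\epsilon_\Gamma(x,y)$ with fixed labels is
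eventually equal to the sign for the ray from $q_i$. The same holds for the signs in $A_V$ and
$A^\sq_{V'}$. The entries of the $Q_j$ converge and satisfy a uniform summable bound. So each entry
of $E$ near $p_i$ converges to the corresponding entry of $E_i=E(X_i,s_i,q_i)$. This is the matrix
\eqref{E} formed at $K_c$, with shift $s_i$ and the ray from $q_i$.

By \eqref{Lip}, discarding the entries of $E$ whose two indices are not both within distance $r$ of
one $p_i$ changes $\Pi(E,G)$ by $O(r^{-1/2})$, uniformly along the sequence.

\emph{Step 3. The limit of $G$.} Pass to a further subsequence, so that the entries of $G$ with row
near $p_i$ and column near $p_j$ converge to a bounded matrix $G_{ij}$. Let
$\wt C_i=J\oplus A^\sq_{\{0\}}$, taken at $\kappa_c$ with shift $s_i$ and the ray from $q_i$. Then
\[
\wt C_iG_{ij}=\delta_{ij}I,\qquad G_{ij}^T=-G_{ji}.
\]
By Lemma~\ref{liouville} below, the bounded solutions of $\wt C_if=0$ are the multiples of one
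vector $u_i$, possibly zero. Hence $G_{ij}=c_{ij}u_iu_j^T$ for $i\ne j$.

The matrix $G_{ii}$ is the only bounded antisymmetric solution of its equation. Indeed, the
difference of two solutions is an antisymmetric multiple of $u_iu_i^T$, and so it is zero. Thus
$G_{ii}=G(s_i,q_i)$ does not depend on the sequence. Define
\[
b(X,s,q)=\Pi\big(E(X,s,q),G(s,q)\big).
\]

\emph{Step 4. The off-diagonal blocks do not contribute.} Truncate each $E_i$ to a finite set of
indices, and put $\mathsf E=\bigoplus E_i$. Let $G^d$ and $G^o$ be the diagonal and off-diagonal
block parts of $(G_{ij})$ on these sets. For small $\zeta$, the matrix
$\mathsf N=\zeta\mathsf E(I+\zeta G^d\mathsf E)^{-1}$ is block diagonal and antisymmetric. Its
blocks therefore satisfy $u_j^T\mathsf N_ju_j=0$, and so $G^o\mathsf NG^o=0$. Thus $G^o\mathsf N$ is
nilpotent, and
\[
\det\big(I+\zeta(G^d+G^o)\mathsf E\big)=\det(I+G^o\mathsf N)\det(I+\zeta G^d\mathsf E)
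=\det(I+\zeta G^d\mathsf E).
\]
Both sides are squares of polynomials in $\zeta$ with constant term $1$. Hence
$\Pi(\mathsf E,G^d+G^o)=\prod_i\Pi(E_i,G_{ii})$. Removing the truncation by Step~2, we obtain
\begin{equation}\label{limit}
\frac{\langle\sigma_V\rangle_K}{\langle\sigma_{V'}\rangle^\sq_{\kappa(K)}}
\to\prod_{i=1}^nb(X_i,s_i,q_i).
\end{equation}

\emph{Step 5. $b(X,s,q)$ depends only on $X$.} By Dirichlet's approximation theorem, there is a
sequence of pairs $(\la,z)\in\Lambda\times\Z^2$ with $\la\to\infty$ and $T_{K_c}z-\la\to0$. Take
\[
n=2,\qquad X_1=X_2=X,\qquad(\la_1,\la_2)=(0,\la),\qquad(z_1,z_2)=(0,z),
\]
and let non-critical $K$ tend to $K_c$ so fast that $|K-K_c||z|\to0$. Then \eqref{regime} holds
with $R=|z|$, and $s_1=s_2=s$. The left side of \eqref{limit} does not depend on $s$, $q_1$ or
$q_2$. So $b(X,s,q_1)\,b(X,s,q_2)$ is a constant. Taking $q_1=q_2$ shows that $b^2$ is constant,
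and it then follows that $b$ does not depend on $q$.

The matrices $G(s,q)$ differ from one another only by changes of sign on whole cities, so they are
uniformly bounded. The arguments of Steps~2 and~3 then show that $b(X,s,q)$ is continuous on the set
of generic pairs $(s,q)$. For every $s$ the generic $q$ are dense. Hence $b$ is a continuous function
of $s\in\R^2$ whose square is constant. So it is a constant $b_X$, and \eqref{limit} becomes
\eqref{main}.

\emph{Step 6. The $b_X$ are not all zero.} Use the sequence of Step~5 with $q_1=q_2=q$. As in
Section~\ref{ordered}, choose a finitely supported antisymmetric $N$ such that
$E(X,s,q)+O_q^{-1}N(O_q^{-1})^T$ is small. It is now indexed by the union of $\cF$ and $\cF^\sq$. Add
a copy of $N$ to $\wt B$ near each of $p_1$ and $p_2$. By Steps 1--4,
\[
\Pi(\wt B-B,B^{-1})\big/\langle\sigma_0\sigma_z\rangle^\sq_{\kappa(K)},
\qquad B=A\oplus J^\sq,
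\]
has a nonzero limit.

In the numerator, average first over the variables of $\cF^\sq$. Since $J^\sq$ is block diagonal, each
copy of $N$ leaves a fixed even polynomial in the variables of $\cF$. By Lemma~\ref{insert}, the
numerator equals $\langle\Phi\,\Phi_\la\rangle_K$. Here $\Phi$ is an odd function of a fixed finite set
of spins, and it is continuous in $K$. If all $b_Y$ were zero, \eqref{main} would force the limit to
vanish. This completes the proof. \qed

\subsection{Proof of Corollary \ref{cor} and of Theorem \ref{thm1}(ii)}
Parts (a) and (b) follow from \eqref{main} and the square lattice results recalled in the
introduction, with $z_i$ a site nearest to $L_K\la_i$. Part (b) with $K=K_c$ is the asymptotic formula
of Theorem~\ref{thm1}(ii). Uniqueness of the periodic state follows as at the end of
Section~\ref{disordered}.

For (c), take $n=2$ and $R=1/\Delta(K)$. Choose $\la_2-\la_1$ so large that both correlations in
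\eqref{main} are within $\Delta(K)$ of their limits at infinite distance. This gives
\[
M_X(K)M_Y(K)=(b_Xb_Y+o(1))\,\big(1-\sinh^{-4}2\kappa(K)\big)^{1/4}.
\]
Fix $Y$ with $b_Y\ne0$, and label the states so that $M_Y$ has the sign of $b_Y$. Since
$1-\sinh^{-4}2\kappa\sim8\sqrt2(\kappa-\kappa_c)$, the assertion follows. \qed

\section{Appendices}\label{sec4}

In this section the graph is the square lattice, and we omit the sign $\sq$.

\subsection{A bound for the inverse of the twisted matrix}

\begin{lemma}\label{bound}
Let $V=\{z_1,\dots,z_n\}$ and $\kappa=\kappa(K)\ne\kappa_c$ be as in Theorem~\ref{thm2}. Then the
entries of $A_V^{-1}$ are uniformly bounded as $R\to\infty$.
\end{lemma}

\begin{proof}
Work first in a large box with plus boundary conditions. That is, put $\xi_e=0$ on the edges that do
not touch the box. Let $c\ne c'$ be corners at the vertices $u,u'$ and in the faces
$\varphi,\varphi'$. We claim that
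\begin{equation}\label{FK}
|A_V^{-1}(c,c')|\le1+\frac{\langle\sigma_\varphi\sigma_{\varphi'}\rangle^*\,
\langle\sigma_u\sigma_{u'}\sigma_V\rangle}{\langle\sigma_V\rangle},
\end{equation}
where the star refers to the dual model with free boundary conditions.

Up to sign, $A_V^{-1}(c,c')$ is the Pfaffian of $A_V$ with $c,c'$ deleted, divided by $\Pf A_V$. By
Kasteleyn's lemma, the sign of a matching of $\cF\setminus\{c,c'\}$ changes along an alternating cycle
exactly when the cycle separates $c$ from $c'$. Including the twist, the sign is therefore
$\pm(-1)^{|D\cap\gamma'|}$. Here $D$ is the set of long edges used, and $\gamma'$ is a fixed set with
$\sigma_{\partial\gamma'}=\sigma_u\sigma_{u'}\sigma_V$.

If $\varphi=\varphi'$, the city splits into two paths. It has one matching if
$\sigma_u\ne\sigma_{u'}$, and none otherwise. The entry is then
$\pm\frac14\langle(1-\sigma_u\sigma_{u'})\sigma_V\rangle/\langle\sigma_V\rangle$, and \eqref{FK} holds.

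If $\varphi\ne\varphi'$, each of the two cities has one matching if an odd number of its terminals is
used by $D$, and none otherwise. So $D$ is the symmetric difference of a fixed dual path from $\varphi$
to $\varphi'$ and the domain walls of a configuration $\sigma$. In particular
$(-1)^{|D\cap\gamma'|}=\pm\sigma_{\partial\gamma'}$. Expand
\[
\xi(D)=\prod_e\big(\xi_e+(1-\xi_e)\mathbf 1_{e\notin D}\big),
\]
and call $e$ open if the second term is taken. For a given set of open edges, the sum over $\sigma$ is
zero or has the modulus of the usual random-cluster weight. It is zero unless two events occur. The first
is that $\varphi$ and $\varphi'$ are connected in the dual configuration. The second is that each cluster
contains an even number of points of $\partial\gamma'$. The first event is decreasing and has probability
$\langle\sigma_\varphi\sigma_{\varphi'}\rangle^*$. The second is increasing and has probability
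$\langle\sigma_{\partial\gamma'}\rangle$; see \cite{Gr}. The FKG inequality gives \eqref{FK}.

The row of $A_VA_V^{-1}=I$ at a terminal expresses the entries at the opposite terminal through those at
corners. With antisymmetry, this reduces all entries to \eqref{FK}. As the box grows, any subsequential
limit of these inverses is a bounded solution of $A_VG=I$. It equals the inverse of $A_V$ on $\ell^2$.
Indeed, that inverse has summable rows, being a finite-rank perturbation of $A^{-1}$ by exponentially
decaying vectors. So \eqref{FK} holds in the whole plane.

Let $g$ be the supremum of the two-point functions of the model and of its dual over distances at least
$R/4$. Since $|\kappa-\kappa_c|\le c/R$, formula \eqref{sq2} and the monotonicity in the distance
\cite{MM} give $g\le cR^{-1/4}$. Griffiths' inequality gives $\langle\sigma_V\rangle\ge cR^{-n/8}$. For
this we use \eqref{sq2} in the first alternative of \eqref{regime}, and the spontaneous magnetization in
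the second.

By Newman's inequality \cite{Ne}, $\langle\sigma_u\sigma_{u'}\sigma_V\rangle$ is at most the sum, over
all pairings, of the products of two-point functions. If $u$ is paired with $u'$, the other $n/2$ factors
are at most $g$. If $u$ is paired with $z_i$ and $u'$ with $z_j$, then $n/2-1$ factors are at most $g$.
In that case one of $|z_i-u|$, $|\varphi-\varphi'|$ and $|u'-z_j|$ is at least $R/4$, which supplies one
more such factor in \eqref{FK}. So the numerator in \eqref{FK} is at most $cg^{n/2}\le cR^{-n/8}$.
\end{proof}

\subsection{A Liouville property}

\begin{lemma}\label{liouville}
Let $\kappa=\kappa_c$ and $\partial\gamma=\{0\}$. The bounded real solutions of $A_\gamma f=0$ form a
space of dimension at most one.
\end{lemma}

\begin{proof}
We use the standard passage to s-holomorphic functions \cite{CS,CHI}. For $\xi_e=\sqrt2-1$, the corner
relations in \eqref{prop} become
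\[
\sqrt2\,a=b-\varsigma b',\qquad\sqrt2\,b=a+\varsigma a',\qquad
\sqrt2\,a'=b'+\varsigma b,\qquad\sqrt2\,b'=a'-\varsigma a .
\]
They attach a sign to each pair of consecutive corners around an edge. The product of these signs is $-1$
around each edge, each face and each vertex other than $0$. It is $+1$ around $0$.

For a corner $c$ at the vertex $u$ in the face $\varphi$, let $\eta_c$ be a square root of the direction
of $\varphi-u$, with one fixed choice for each of the four directions. The signs of
$\re(\bar\eta_c\eta_{c'})$ for consecutive corners have product $-1$ around every edge, face and vertex.
So, after changes of sign, $f$ becomes a function on the double cover branched at $0$, with opposite
values on the two sheets. The relations then say that for each edge $e$ there is a complex number
$\Psi(e)$ such that $f(c)=\re(\bar\eta_c\Psi(e))$ at its four corners.

The north-east and south-west corners form two mutually dual square lattices, and their values $\eta_c$
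are orthogonal. Two edges that share a north-west or south-east corner give the same value of $f$ there.
These identities are the discrete Cauchy--Riemann equations between the two lattices. Add the four
equations around a north-east corner. We find that $f$ is harmonic there, unless the four surrounding
south-west corners encircle $0$. This happens only for the north-east corner $c_0$ at the vertex $0$.

Suppose that $f$ is bounded and $f(c_0)=0$. Then $|f|$ is a bounded function on the north-east lattice
that is subharmonic away from $c_0$ and vanishes at $c_0$. By the recurrence of simple random walk, it
vanishes identically. By the Cauchy--Riemann equations, $f$ is then constant on the double cover of the
south-west lattice. Since it changes sign between the sheets, it is zero there too. Hence $\Psi=0$ and
$f=0$. So a bounded solution is determined by its value at $c_0$.
\end{proof}

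\end{document}
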